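\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\e{\varepsilon}\def\la{\lambda}\def\pa{\partial}
\def\LL{\mathcal L}\def\NN{\mathcal N}\def\OO{\mathcal O}\def\CC{\mathcal C}
\def\HH{\mathcal H}\def\EE{\mathcal E}\def\BB{\mathcal B}
\def\lo{\mathrm{lo}}\def\ol{\overline}\def\les{\lesssim}
\def\jb#1{\langle #1\rangle}

\begin{document}
\title{Global regularity for 2D hydroelastic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-dimensional irrotational water waves of infinite depth under a massless elastic sheet, with gravity $g\ge0$ and tension $\sigma\ge0$. We prove that a smooth solution of any size remains smooth as long as the interface satisfies a chord-arc condition. Consequently, smooth data with energy below an explicit threshold generate global smooth solutions. The data need not be localized, and their higher derivatives may be arbitrarily large. The proof combines a spatially localized quartic energy inequality with interaction Morawetz estimates at the regularity of the conserved energy.
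\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Free boundary Euler equations and hydroelastic waves}
Consider an ideal fluid of unit density in the region $\Omega_t\subset\mathbb C$ below a moving curve. Its velocity $\mathbf v$ and pressure $p$ satisfy
\[
\mathbf v_t+\mathbf v\cdot\nabla\mathbf v=-\nabla p-ge_2,\qquad
\operatorname{div}\mathbf v=\operatorname{curl}\mathbf v=0 .
\]
The curve moves with the fluid and is covered by a thin elastic sheet, such as a layer of ice. We parametrize it by arclength, as $z(t,s)=x+iy$, with $z_s=e^{i\theta}$ and curvature $\kappa=\theta_s$. In the model of Plotnikov--Toland \cite{PT}, with unit rigidity and tension $\sigma$, the pressure on the interface is
\[
p=\kappa_{ss}+\tfrac12\kappa^3-\sigma\kappa .
\]
Let $\psi$ be the trace of the velocity potential. Let $\NN$ be the Dirichlet--Neumann operator for the outer normal $iz_s$, defined by harmonic extension with finite Dirichlet integral. Then $z_t=(T+iU)z_s$, where
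\[
U:=\NN\psi,\qquad T(s):=\int_{-\infty}^s\kappa U,
\]
and the equations of motion are
\begin{equation}\label{HE}
\left\{\begin{array}{l}
\theta_t=U_s+T\theta_s,\qquad y_t=U\cos\theta+T\sin\theta,\\[2pt]
\psi_t=T\psi_s+\frac12(U^2-\psi_s^2)-p-gy .
\end{array}\right.
\end{equation}

Ambrose--Siegel \cite{AS} proved local well-posedness in the periodic case, and Liu--Ambrose \cite{LA} treated sheets with mass. Wan--Yang \cite{WY1} lowered the required regularity by using a cubic modified energy, but their threshold lies strictly above the energy space. For data of size $\e$, Yang \cite{Ya} obtained a lifespan of order $\e^{-2}$. See also \cite{To,GHW} for travelling waves, \cite{WY2} for modulational instability, and \cite{WY3,LY} for control and stabilization. We are not aware of an earlier global regularity theorem for the Cauchy problem \eqref{HE}.

For two-dimensional water waves without a sheet, Wu \cite{Wu} proved almost global existence of gravity waves. Global solutions were constructed in \cite{IP1,AD} for gravity waves, and by Ionescu--Pusateri \cite{IP2} and Ifrim--Tataru \cite{IT1} for capillary waves. These theorems concern small, localized data, and their proofs depend on pointwise decay.

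\subsection{The main results}
The system conserves the energy
\begin{equation}\label{energy}
E=\int_\R\Big[\tfrac12\psi\NN\psi+\tfrac12\kappa^2+\sigma(1-\cos\theta)+\tfrac g2y^2\cos\theta\Big]ds .
\end{equation}
Define the chord-arc constant and the higher order norms by
\[
\CC(t):=\sup_{s\ne s'}\frac{|s-s'|}{|z(s)-z(s')|},\qquad
M_N(t):=\|\kappa\|_{B^N_{2,\infty}}+\big\||\pa_s|^{1/2}\psi\big\|_{B^N_{2,\infty}} .
\]
Recall that $H^N\subset B^N_{2,\infty}\subset H^{N'}$ for $N'<N$. A state is \emph{smooth} if $\theta,y,\psi\in H^\infty(\R)$, $y_s=\sin\theta$, and $\CC<\infty$. A smooth solution is a solution of \eqref{HE} which is $C^1$ in time with values in smooth states.

\begin{theorem}[Global regularity]\label{T1}
Let $g,\sigma\ge0$, and let $(\theta_0,y_0,\psi_0)$ be a smooth state with energy $E$. Assume that one of the following holds:
\begin{itemize}
\item[(a)] $E<(16-8\sqrt2)\,\sigma^{1/2}$;
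\item[(b)] $E<\frac3{10}\,g^{1/4}$ and $\|\theta_0\|_{L^\infty}<\pi/3$.
\end{itemize}
Then \eqref{HE} has a unique smooth solution on $[0,\infty)$ with these data. Moreover, $\CC(t)$ is bounded and each $M_N(t)$ grows at most exponentially.
\end{theorem}

The thresholds serve only to keep the interface away from self-contact. The underlying estimate holds for data of any size.

\begin{theorem}[Large solutions]\label{T2}
Let $g,\sigma\ge0$ and $N\ge10$. If a smooth solution satisfies $\CC(t)\le L$ on $[0,t_*)$, then
\begin{equation}\label{mainest}
M_N(t)\le Ce^{Ct}\,(1+M_N(0)),\qquad 0\le t<t_*,
\end{equation}
where $C=C(N,L,E,g,\sigma)$. If the maximal time of smooth existence $t_*$ is finite, then $\limsup_{t\to t_*}\CC(t)=\infty$.
\end{theorem}

\begin{remark}[Self-contact]
The angle $\theta$ varies by at most $1$ on arcs of length $1/(2E)$. If $\sigma>0$, then also $|z(s)-z(s')|\ge|s-s'|-E/\sigma$. In that case a singularity can occur only if two distinct parts of the interface approach each other. Such splash singularities exist for capillary waves \cite{Ca}. We do not construct them for \eqref{HE}.
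\end{remark}

\begin{remark}
We make no claim about decay, or about uniqueness for data that are merely of finite energy. The proof uses local smoothing on the line and does not apply to periodic waves.
\end{remark}

\subsection{Main ideas of the proof}
The energy controls the $L^2$ norm of $u\approx\kappa-i|\pa_s|^{1/2}\psi$, and this norm can be made small by scaling. There are two tasks:
\begin{itemize}
\item[1)] reduce the increment of a high frequency energy to quartic terms;
\item[2)] integrate these terms in time, using only the $L^2$ norm of $u$.
\end{itemize}

\subsubsection{The quartic energy inequality}
For the first task we follow the central idea of \cite{IP2}; see also \cite{Wu,AD,HIT}. The relation $\omega\approx|\xi|^{5/2}$ has no three-wave resonances away from frequency zero. Cubic energy increments can therefore be removed by dividing by the phase in Fourier space. As in \cite{IP2}, this creates multipliers of size $(\text{low frequency})^{-1/2}$, and the correction is switched off at the lowest frequencies. Here those frequencies remain in a transport term. Arclength coordinates, as in \cite{HLS,AS}, make the principal part constant coefficient.

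\subsubsection{Bilinear estimates}
In \cite{IP2} the quartic terms are integrated by pointwise decay. We have no decay, and Sobolev embedding loses $3/2$ derivatives. Instead we prove the quartic inequality for energy \emph{densities}, and insert it in an interaction Morawetz identity \cite{CKSTT,PV}. This gives bilinear $L^2$ estimates, which in turn bound the quartic terms. The coupling of density-flux identities with translated interaction functionals is due to Ifrim--Tataru \cite{IT2,IT3}. Koch--Tataru \cite{KT} used the cancellation of the quartic symbol on the diagonal to reach low regularity for the cubic Schr\"odinger equation. We need no defocusing condition, because the energy is subcritical.

\subsubsection{The Dirichlet--Neumann operator}
Cauchy's theorem, with a pole of high order just outside the fluid, gives a local expansion of $\NN$ on any chord-arc curve. The nonlocal part of the flow then enters through a term $b|\pa_s|\ol u$ with real coefficient $b$. We can bound $b_t$ only in terms of a frequency $\Lambda$ determined by $M_N$. We therefore remove this term above frequency $\Lambda^{6/11}$ and accept a loss in the bilinear estimates below it. The loss decreases to a power of $\log\Lambda$ at frequency $\Lambda$, where it is harmless.

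\subsection{Organization}
Section \ref{S2} states the bootstrap proposition and deduces the theorems from it. Section \ref{S3} derives the scalar equation. The localized quartic energy inequality is proved in section \ref{S4}, and the bilinear estimates in section \ref{S5}. The appendices treat the Dirichlet--Neumann operator and local existence.

\section{Preliminaries}\label{S2}

\subsection{Notation and basic lemmas}
Let $D=-i\pa_s$, $H=-i\operatorname{sgn}D$, and $F^h(s)=F(s+h)$. Fix
\[
\delta=10^{-3},\qquad\la_*=10^6,\qquad\la_j=e^{\delta|j|}\quad(j\in\mathbb Z).
\]
Choose a smooth partition of unity $1=\sum_j\varphi_j$ with $\varphi_{-j}(\xi)=\varphi_j(-\xi)$. For $j>0$ we take $\varphi_j(\xi)=\varphi(\xi/\la_j)$, with $\varphi\ge0$ supported in $[e^{-\delta},e^\delta]$. Write $F_j=P_jF=\varphi_j(D)F$ and $P_{\le\eta}=\sum_{\la_j\le\eta}P_j$. Indices $j,k$ are \emph{adjacent} if $|j-k|\le10$, and \emph{separated} otherwise. Three numbers of nearly equal modulus cannot have a small signed sum, so:
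\begin{itemize}
\item[(F)] Let $\mu=\max(\la_j,\la_k,\la_l)\ge10$. If frequencies from the three blocks satisfy $|\xi\pm\xi'\pm\xi''|\le\mu/2$, then each of $j,k,l$ is separated from at least one of the other two.
\end{itemize}

The symbol $\LL(F_1,\dots,F_n)$ denotes any function bounded pointwise by
\[
\int|F_1^{h_1}|\cdots|F_n^{h_n}|\,d\pi(h),\qquad\text{where }\ \pi\ge0,\quad\int\jb h^2d\pi\les1,
\]
and $\pi$ is independent of time. A symbol is \emph{smooth at scale $\la$} if each of its first ten derivatives gains a factor $\la^{-1}$.

\begin{lemma}\label{Len}
If $\CC\le L$, the four integrals in \eqref{energy} are nonnegative, and
\[
\|\NN\|_{\dot H^{1/2}\to\dot H^{-1/2}}\les_L1,\qquad
\|\kappa\|_{L^2}^2+\|\psi\|_{\dot H^{1/2}}^2+g\|y\|_{L^2}^2\les_LE .
\]
\end{lemma}
\begin{proof}
By \cite{Tu}, an $L$-bi-Lipschitz map $z:\R\to\mathbb C$ extends to an $L'$-bi-Lipschitz homeomorphism $Z$ of $\mathbb C$, with $L'=L'(L)$. Pulling the Dirichlet integral back to a half-plane gives $\int\psi\NN\psi\approx\|\psi\|^2_{\dot H^{1/2}}$, and hence the bound for $\NN$. By Green's formula, $\frac12\int y^2\cos\theta$ is the integral of $|\operatorname{Im}\zeta|$ over the symmetric difference of $\Omega$ and the lower half-plane. For $|r|\le|y(s)|/(2L')$, the number $\operatorname{Im}Z(s+ir)$ has the sign of $y(s)$ and modulus at least $|y(s)|/2$. For one sign of $r$ these points belong to the symmetric difference. Thus $\int y^2\cos\theta\gtrsim\|y\|_{L^2}^2$.
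\end{proof}

\subsection{The main proposition}
Set
\[
q=\psi_s,\qquad f=q-iU,\qquad a(\xi)=(1+\sigma\xi^{-2})^{1/2},\qquad\omega(\xi)=|\xi|^{5/2}a(\xi),
\]
and define
\[
u_j=a(D)\kappa_j-i|D|^{1/2}\psi_j\quad(j\ne0),\qquad u_0=P_0(\kappa+iq).
\]
From now on the subscript $0$ denotes the lowest frequency block. Both $\kappa_j$ and $\la_j^{-1/2}q_j$ are obtained from $u_j$ and $\ol{u_{-j}}$ by smooth multipliers of size $O(1)$. Given $\Lambda\gg1$, let $A=(\log\Lambda)^{100}$ and
\[
c_\la=\e\min\{1,(\Lambda/\la)^N\},\qquad
K_\la=A\min\big\{\la^{1/2},\ \max(1,\Lambda/\la)^{3/5}\big\}.
\]
The two expressions in $K_\la$ agree at $\la=\Lambda^{6/11}$. We abbreviate $c_j=c_{\la_j}$ and $K_j=K_{\la_j}$. Mixed norms $L^pL^r$ are taken over $[0,t_1]\times\R$.

\begin{proposition}[Main bootstrap]\label{main}
Let $N\ge10$ and $L\ge1$. Let $\e$ be sufficiently small depending on $N,L$, and let $\Lambda\ge\Lambda_0(\e)$. Consider a smooth solution on $[0,t_1]$, $t_1\le1$, with $\CC\le L$, $\|u_j(0)\|_{L^2}\le c_j$, and
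\begin{equation}\label{small}
g+\sigma+g\|y\|_{L^2}+\|\kappa\|_{L^2}+\|f\|_{H^{-1/2}}+\sup_j\|u_j\|_{L^2}\le\e .
\end{equation}
Assume that, whenever $\la_k\le\la_j$ and $h\in\R$,
\begin{align}
\|u_j\|_{L^\infty L^2}&\le2c_j,\label{B1}\\
\|u_ju_k^h\|_{L^2L^2}&\le2\jb h\la_j^{-3/4}(K_j+K_k)^{1/2}c_jc_k&&(j,k\text{ separated}),\label{B2}\\
\|\pa_s(u_j\ol{u_k^h})\|_{L^2L^2}&\le2\jb{\la_jh}^2\la_j^{1/4}K_j^{1/2}c_jc_k&&(j,k\text{ adjacent}).\label{B3}
\end{align}
Then these three bounds hold with the leading factor $2$ replaced by $3/2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T2}]
The scaling $(z,\psi)\mapsto(Rz,R^{-1/2}\psi)(R^{-5/2}t,R^{-1}s)$ preserves $\CC$ and replaces $(E,\sigma,g)$ by $(E/R,\sigma/R^2,g/R^4)$. By Lemma \ref{Len}, we can choose $R$ so that \eqref{small} holds throughout. Let
\[
\Lambda^N=\max\big\{\Lambda_0^N,\ \e^{-1}\sup_j\la_j^N\|u_j(0)\|_{L^2}\big\}.
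\]
For a smooth solution, the best constant in \eqref{B1}--\eqref{B3} is continuous in $t_1$, and is at most $1$ at $t_1=0$. Proposition \ref{main} thus gives $\sup_j\la_j^N\|u_j(t)\|_{L^2}\le2\e\Lambda^N$ for $t\le1$. Iteration proves \eqref{mainest}. If $t_*<\infty$, the equations \eqref{HE} then also bound $\theta,y,\psi$ in $L^2$ up to $t_*$. The solution extends by Proposition \ref{local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
It suffices to bound $\CC$. If the oscillation of $\theta$ is at most $\vartheta<\pi$, then $\CC\le1/\cos(\vartheta/2)$.

(a) Suppose that the range of $\theta$ contains $[-\theta_-,\theta_+]$, where $\theta_\pm\ge0$ and $\theta_++\theta_-=\vartheta\le\pi$. Since $\theta$ vanishes at both ends,
\[
E\ge2\sqrt\sigma\int|\sin(\theta/2)\theta_s|\ge8\sqrt\sigma\sum_\pm\Big(1-\cos\frac{\theta_\pm}2\Big)\ge16\sqrt\sigma\Big(1-\cos\frac\vartheta4\Big).
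\]
Hence the oscillation stays a fixed distance below $\pi$.

(b) While $|\theta|\le\pi/3$, we have $\|y\|_{L^2}^2\le4E/g$ and $\|y_{ss}\|^2_{L^2}\le2E$. Therefore
\[
\|\sin\theta\|_{L^\infty}^2\le\|y\|_{L^2}^{1/2}\|y_{ss}\|_{L^2}^{3/2}\le2^{5/4}g^{-1/4}E<3/4 .
\]
By continuity, $|\theta|<\pi/3$ at all times.
\end{proof}

\subsection{Consequences of the bootstrap assumptions}
We now work under the hypotheses of Proposition \ref{main}, with $A^{-1/4}\le\e$. Implicit constants depend only on $N,L$. We have $A\le K_\la\le A\la^{1/2}$. The function $\la^{-1/2}K_\la$ is nonincreasing and $\la^{3/5}K_\la$ is nondecreasing. Moreover,
\begin{equation}\label{K}
K_\nu\le\la^{3/11}K_\la,\qquad\nu^{1/2}K_\nu\le\la^{6/11}K_\la\qquad(\nu\le\la).
\end{equation}
Define
\[
S_\la=K_\la^{1/6}\la^{0.1},\qquad\tau_\la=K_\la^{1/2}\la^{-0.61}.
\]
For $\mu\ge\la$,
\begin{equation}\label{growth}
S_\la\le S_\mu\le(\mu/\la)^{0.2}S_\la,\qquad\tau_\mu\le(\la/\mu)^{0.36}\tau_\la,\qquad\la^{1/2}\tau_\la S_\la=\la^{-0.01}K_\la^{2/3}.
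\end{equation}

Apply $\|\rho\|_{L^\infty}^3\les\|\rho_s\|_{L^2}^2\|\rho\|_{L^1}$ to $\rho=|u_k|^2$. By \eqref{B3} and \eqref{K},
\begin{equation}\label{S}
\|u_k\|_{L^6L^\infty}\les S_{\la_k}c_k,\qquad\sum_{\la_k\les\mu}\|u_k\|_{L^6L^\infty}\les\e S_\mu .
\end{equation}
For separated $k,l$, with $\nu=\la_l\le\mu=\la_k$, \eqref{B2} and Bernstein's inequality give
\begin{equation}\label{T}
\|u_ku_l^h\|_{L^2L^2}\les\jb h\tau_\mu c_kc_l,\qquad
\|u_ku_l^h\|_{L^4L^2}\les\jb h\tau_\mu^{1/2}\nu^{1/4}c_kc_l .
\end{equation}
Finally, let $\la_k\approx\la_l\approx\mu$, and let $\mathcal M$ be a bilinear operator with symbol $O(1)$, smooth at scale $\mu$. Then
\begin{equation}\label{M}
\|\pa_s\mathcal M(u_k,\ol{u_l})\|_{L^2L^2}\les\mu^{1/4}K_\mu^{1/2}c_\mu^2 .
\end{equation}
The same holds for $\mathcal M(u_k,u_l)$ if $kl<0$.

\smallskip\noindent\emph{Conventions.} When the output block $j$ is fixed, we write $\la,K,S,\tau$ for the quantities at frequency $\la_j$. Each nonlinear term has a factor of frequency $\gtrsim\la$, which contributes $O(c_j)$, and another factor, which contributes $O(\e)$. We omit these amplitudes inside proofs. We also omit powers of $\log(2+\mu)$ caused by summing over blocks below the top frequency $\mu$. They are absorbed by the power gains in $\la$ and by the geometric convergence of the sums in $\mu$. The only sum that does not converge geometrically is \eqref{HH}, where the logarithm is displayed.

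\section{Derivation of the main scalar equation}\label{S3}

\subsection{Expansion of the normal velocity}
Let $q'=q-q_0$ and $b=U-Hq'$. The function $b$ is real, and
\begin{equation}\label{fb}
f=q_0+2\sum_{l<0}q_l-ib .
\end{equation}
The supports of $\varphi_0$ and $\varphi_{\pm1}$ overlap, and it is convenient to define the blocks of $b$ by $b_0=U_0$ and $b_j=U_j-Hq_j$ for $j\ne0$. These sum to $b$, agree with $P_jb$ for $|j|\ge2$, and satisfy $b_{-j}=\ol{b_j}$. The next two results are proved in Appendix \ref{AA}.

\begin{proposition}\label{DN}
Assume $\CC\le L$ and $\|\kappa\|_{L^2}\le\e$, and let $\psi\in H^\infty$ be arbitrary. For $j>0$,
\begin{equation}\label{exp}
b_j=\sum_{n\ge1}R_{j,n}(\kappa,\dots,\kappa;f)+r_j,\qquad\|r_j\|_{L^2}\les\e\la^{-N-10}\|f\|_{H^{-1}} .
\end{equation}
Each $R_{j,n}$ is $P_j$ applied to a translation-invariant multilinear operator, symmetric in its first $n$ arguments, and
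\begin{equation}\label{Rn}
R_{j,n}(\kappa_{k_1},\dots,\kappa_{k_n};f_l)=C^n\min\Big(1,\frac\la{\la_l}\Big)\prod_{i\le3}\frac1{\la+\la_{k_i}}\prod_{i>3}\frac1{\la_{k_i}}\ \LL(\kappa_{k_1},\dots,\kappa_{k_n},f_l).
\end{equation}
The symbols of $R_{j,1}$ and $R_{j,2}$ are purely imaginary and smooth at scale $\la$. Moreover,
\begin{align}
R_{j,1}(\kappa_k;q_l)&=-\pa_sP_j(\pa_s^{-2}\kappa_k\cdot q_l)&&(k\ne0,\ l<0),\label{R1}\\
\pa_s^2R_{j,1}(\kappa;F)&=-F\pa_s\kappa_j+\sum_{|k-j|\le20}\LL(\kappa_k,\pa_sF)&&(\operatorname{supp}\widehat F\subset\{|\xi|\le\la/100\}).\label{R1lo}
\end{align}
\end{proposition}

Order the curvature factors so that $\la_{k_1}\ge\la_{k_2}\ge\cdots$, and let $\mu=\max(\la_{k_1},\la_l)$. A nonzero term of degree $n'$ has $\mu\gtrsim\la/n'$ and $\la+\la_{k_1}\gtrsim\mu/n'$. Also $\sum_k\la_k^{-1}\|\kappa_k\|_{L^\infty}\les\e$. Keeping the first $n$ curvature factors, $n\in\{1,2,3\}$, and summing over the others, we obtain
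\begin{equation}\label{tail}
\sum_{n'\ge n}R_{j,n'}=\la^{1/2-n}\sum_{k_1,\dots,k_n,l}\frac\la\mu\min\Big(1,\frac\mu\la\Big)^{N+10}\LL(\kappa_{k_1},\dots,\kappa_{k_n},\la_l^{-1/2}f_l).
\end{equation}
Let $b_j^{\ge n}$ denote this sum plus $r_j$.

\begin{lemma}\label{Lb}
For all $j$,
\begin{equation}\label{b}
\|b_j\|_{L^\infty L^2}\les c_j,\qquad\|b_j\|_{L^6L^\infty}\les Sc_j,\qquad\|b_j\|_{L^2L^2}\les A^{1/2}\la^{-1}c_j .
\end{equation}
For $j>0$ and $n\in\{1,2,3\}$,
\begin{equation}\label{bn}
\|b_j^{\ge n}\|_{L^{6/n}L^2}\les\e\la^{1/2-n}S^nc_j .
\end{equation}
Finally,
\begin{equation}\label{bt}
\|T\|_{L^\infty L^\infty}\les\e\Lambda^{1/2},\qquad\|\pa_tb\|_{L^\infty H^{-2}}\les\e\Lambda .
\end{equation}
\end{lemma}

\subsection{The transport velocity}
For the output block $j$, put $F_\lo=P_{\le4+\delta\la}F$ and
\[
V_j=T_\lo-q_0,\qquad Y_\la=P_{\le8+3\delta\la}(\kappa U)-\pa_sq_0 .
\]
Then $\pa_sV_j=\LL(Y_\la)$. If $\la_j,\la_k\le2\mu$, integrating the difference of the two averaging kernels gives
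\begin{equation}\label{Vdiff}
V_k^h-V_j=\mathsf k*Y_\mu,\qquad\|\mathsf k\|_{L^\infty}\les1,\qquad\|\mathsf k\|_{L^1}\les|h|+\la_j^{-1}+\la_k^{-1}.
\end{equation}
The kernel $\mathsf k$ decays rapidly beyond this last length.

\begin{lemma}
For $\eta\ge1$ let $\HH_\eta=P_{\le\eta}\sum_{\la_k,\la_l\ge5\eta}\kappa_kU_l$. Then
\begin{equation}\label{HH}
\|\HH_\eta\|_{L^2L^2}\les\e^2\eta^{-1/4}K_\eta^{1/2}\log\Lambda .
\end{equation}
The difference $P_{\le\eta}(\kappa U)-\HH_\eta$ involves only frequencies $\le8\eta$. Up to logarithms of $\eta$, its norm is $O(\e\eta^{1/2}S_\eta)$ in $L^2L^2$ and $O(\e\eta^{1/2})$ in $L^\infty L^1$.
\end{lemma}
\begin{proof}
Consider inputs of frequency $\approx\mu$. The term $\kappa_kb_l$ has $L^2L^2$ norm $O(A^{1/2}\mu^{-1/2}c_\mu^2)$, by \eqref{b}. Express the remaining terms $\kappa_kHq_l$ through $u$. Products of type $uu$ or $\ol u\,\ol u$ involve indices of opposite sign, so \eqref{B2} applies. The coefficient of $\widehat u(\xi)\ol{\widehat u(\xi')}$ is a symmetric cutoff times
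\[
\frac i4\Big(\frac{|\xi|^{1/2}}{a(\xi')}-\frac{|\xi'|^{1/2}}{a(\xi)}\Big).
\]
This vanishes at $\xi=\xi'$, so \eqref{M} applies. Both cases give $\mu^{-1/4}K_\mu^{1/2}c_\mu^2$. Since $\mu^{-1/4}K_\mu^{1/2}$ is nonincreasing and $\sum_kc_k^2\les\e^2\log\Lambda$, we obtain \eqref{HH}. The other claims follow from \eqref{S} and \eqref{b}.
\end{proof}

\subsection{Acceptable remainders}
\begin{definition}
We write $F\in\OO_j$ if, for all $h$,
\begin{align}
\|F\|_{L^{3/2}L^2}&\les\e c_j(\la K)^{3/4},\label{O1}\\
\|Fu_j^h\|_{L^1L^1}&\les\e c_j^2\jb h^2(1+\la^{-1/200}K).\label{O2}
\end{align}
We call $F$ \emph{small} if $\|F\|_{L^{3/2}L^2}\les\e c_j(1+\la^{-1/200}K^{3/4})$. Small terms belong to $\OO_j$.
\end{definition}

A \emph{cubic term} is a translation-invariant trilinear expression in the indicated blocks or their conjugates, summed over those blocks. Its output frequency is within $\la/50$ of the block $j$ if $\la>\la_*$, and is $O(1)$ otherwise.

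\begin{lemma}\label{rules}
The following belong to $\OO_j$:
\begin{itemize}
\item[(a)] cubic terms $\la^{1/2}\LL(u_k,u_l,u_m)$, with $k,l,m$ not all adjacent to $j$;
\item[(b)] cubic terms $\la\mu^{-1/2}\LL(u_k,u_l,b_m)$, with $\la_m\le\mu/10$ and $\mu=\max(\la,\la_k,\la_l)$;
\item[(c)] sums of terms $\LL(u_k,u_l,b_m)$, with $\la_m\ge\max(\la,\la_k,\la_l)/10$;
\item[(d)] $\LL(Y_\la,u_k)$, $\LL(\pa_sq_0,u_k)$ and $\LL(\pa_sb_\lo,u_k)$, with $\la/2\le\la_k\le2\la$.
\end{itemize}
\end{lemma}
\begin{proof}
Terms in which all frequencies are $O(1)$ are small, so we may use (F).

(a) Let $\mu$ be the top input frequency. If $\mu\les\la$, the norm in \eqref{O1} is $O(\la^{1/2}S^2)$. For \eqref{O2}, pair $u_j^h$ with a separated input. This gives $\la^{1/2}\tau S$, which suffices by \eqref{growth}. If $\mu\gg\la$, the top input is separated from another input by (F). The $L^{3/2}L^2$ norm is then $O(\la^{1/2}\tau_\mu S_\mu)$, and the sum is small.

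(b) The norm in \eqref{O1} is $O(\la\mu^{-1/2}S_\mu^2)$, which sums to $O(\la^{1/2}S^2)$. By (F), the largest of the blocks $j,k,l$ is separated from another one. Put this pair in $L^2L^2$ and $b_m$ in $L^6L^\infty$. This gives $\la^{1/2}\tau_\mu S_\mu$ in \eqref{O2}.

(c) Put $b_m$ in $L^2L^2$, one other factor in $L^6L^\infty$, and the last in $L^\infty L^\infty$. The bound $A^{1/2}\la_m^{-1/2}S_{\la_m}$ shows that the sum is small.

(d) The terms with $\pa_sq_0$, $\pa_sb_0$ or $\pa_sr_m$ are small. So is the part of $Y_\la$ given by \eqref{HH}, which contributes $\la^{-1/4}K^{1/2}S\log\Lambda$; recall that $\log\Lambda\le K^{1/100}$. We may now assume $\la>\la_*$. In the rest of $Y_\la$, the curvature factor is separated from $j$. We obtain $\la^{1/2}S^2$ in \eqref{O1} and $\la^{1/2}\tau S$ in \eqref{O2}.

It remains to insert \eqref{exp} in $\pa_sb_m$, with $\nu=\la_m\le2\delta\la$. If the top curvature frequency is at most $\la/4$, use \eqref{tail} with $n=1$. The curvature factor is separated from $j$ and the coefficient is $\nu^{1/2}$, so we get the same two bounds. Otherwise the top frequency is $\mu\gtrsim\la$. By \eqref{tail} with $n=2$, terms with at least two curvature factors contribute $\nu^{1/2}\mu^{-1}S_\mu^3$ in $L^2L^2$, and are small. The terms $R_{m,1}(\kappa;b)$ fall under (c). Finally, \eqref{R1} and \eqref{M} give
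\[
\|\pa_sR_{m,1}(\kappa_{k_1};q_l)\|_{L^2L^2}\les\nu\mu^{-5/4}K_\mu^{1/2}.
\]
After summation and multiplication by $u_k$, this contributes $\la^{-1/4}K^{1/2}S$, which is small.
\end{proof}

\subsection{The equation for $u_j$}
A \emph{resonant term} is a sum of $O(1)$ expressions $iP_j\mathcal M(u_k,\ol{u_l},u_m)$. Here $k,l,m$ are adjacent to $j$, and the symbol of $\mathcal M$ is real, of size $O(\la^{1/2})$, and smooth at scale $\la$. Resonant terms satisfy \eqref{O1}. Write $u^+=u$ and $u^-=\ol u$.

\begin{proposition}\label{Peq}
For $\la>\la_*$,
\begin{equation}\label{eq}
(\pa_t+i\omega(D)-V_j\pa_s)u_j=Q_j-b_\lo|D|\ol{u_{-j}}+C_j+F_j,
\end{equation}
where $C_j$ is resonant and $F_j\in\OO_j$. The quadratic term is a sum of terms $Q_{jkl}(u_k^\pm,u_l^\pm)$ with $k,l\ne0$. If $\nu=\la_l\le\mu=\la_k$, their symbols are purely imaginary and have size
\begin{equation}\label{Q}
(\la/\mu)^3\mu\nu^{1/2}.
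\end{equation}
For $\la\le\la_*$,
\begin{equation}\label{eqlow}
\|(\pa_t-V_j\pa_s)u_j\|_{L^{3/2}L^2}\les A^{3/4}c_j .
\end{equation}
\end{proposition}
\begin{proof}
For $j\ne0$, \eqref{HE} gives
\begin{multline*}
(\pa_t+i\omega)u_j=a(D)\big[\pa_s^2b_j+\pa_sP_j(T\kappa)\big]\\
-i|D|^{1/2}P_j\Big[Tq+\frac{(Hq')^2-q'^2}2+bHq'-q_0q'+\frac{b^2-q_0^2-\kappa^3}2-gy\Big].
\end{multline*}
Let $\la>\la_*$ and $j>0$; for $j<0$ use $b_j=\ol{b_{-j}}$. Insert \eqref{exp} and \eqref{fb}, and set
\[
Q_j=-2a(D)\pa_s^3P_j\sum_{l<0<k}\pa_s^{-2}\kappa_k\cdot q_l-\frac i2|D|^{1/2}P_j\big[(Hq')^2-q'^2\big].
\]
The second expression vanishes on frequencies of opposite sign. This proves \eqref{Q}.

\emph{Low frequency coefficients.} Take the terms with coefficient $T_\lo$, $q_0$ or $b_\lo$, including $\pa_s^2R_{j,1}(\kappa;q_0-ib_\lo)$. Use \eqref{R1lo} and commute the coefficients with the multipliers. Modulo Lemma \ref{rules}(d), their sum is
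\[
V_j\pa_su_j-b_\lo|D|\big(a(D)\kappa_j+i|D|^{1/2}\psi_j\big)=V_j\pa_su_j-b_\lo|D|\ol{u_{-j}} .
\]

\emph{The rest of $T$.} A block $T_m$ with $\eta=\la_m\gtrsim\la$ contributes
\[
(\la/\eta)^{1/2}\LL(P_m(\kappa U),u_k),\qquad\la_k\les\eta .
\]
The part coming from $\HH_{2\eta}$ is small, by \eqref{HH} and \eqref{growth}. In the rest, write $U=Hq'+b$. We obtain cubic terms $\la^{1/2}\LL(u,u,u)$ and terms of types (b), (c).

\emph{The rest of $b$.} A block $b_m$ with $\eta=\la_m\gtrsim\la$, in $R_{j,1}(\kappa;b)$ or in $bHq'$, contributes
\[
(\la\eta)^{1/2}\LL(b_m,u_k),\qquad\la_k\les\eta .
\]
Expand $b_m$ once more. Its part $b_m^{\ge2}$ contributes $\la^{1/2}\eta^{-1}S_\eta^3$ in $L^2L^2$, and the sum is small. By \eqref{Rn}, its part $R_{m,1}(\kappa;f)$ gives cubic terms $\la^{1/2}\LL(u,u,u)$ and terms of types (b), (c).

\emph{The other terms.} The same description applies to $\pa_s^2R_{j,2}(\kappa,\kappa;f)$ and to $|D|^{1/2}P_j\kappa^3$. The terms $\pa_s^2b_j^{\ge3}$ and $|D|^{1/2}P_j(b^2)$ are small: Lemma \ref{Lb} bounds them by $\la^{-1/2}S^3$ and $\la^{-1/2}A^{1/2}S$. For gravity, split $\kappa$ at frequency $\la/10$ in the identity $z_{ss}=i\kappa z_s$. This gives
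\[
\la\|P_jz_s\|_{L^2}\les c_j+\e\la^{1/2}\sum_{\la_k\approx\la}\|P_kz_s\|_{L^2}.
\]
Absorbing the last term yields $\|P_jz_s\|_{L^2}\les\la^{-1}c_j$. Since $g\le\e$, the term $g|D|^{1/2}y_j$ is small.

\emph{Resonant terms.} By Lemma \ref{rules}(a), only cubic terms with all indices adjacent to $j$ remain. The output frequency forces the pattern $u\ol uu$. Every intermediate frequency above is $\gtrsim\la$, so the symbols are smooth at scale $\la$. In the variables $(\kappa,\psi)$, all symbols in the equations for $\kappa$ and $\psi$ are real. The first equation is odd in $\psi$ and the second is even. Since $|D|^{1/2}\psi=\frac i2(u-\ol u)$, all symbols in the equation for $u$ are purely imaginary. This proves \eqref{eq}.

For $\la\le\la_*$, including $j=0$, the linear terms, gravity, $\pa_s^2U_j$, and all terms with bounded input frequencies are $O(\e)$ in $L^\infty L^2$, apart from the transport term. Every other term was estimated above and satisfies \eqref{O1}. This gives \eqref{eqlow}.
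\end{proof}

To leading order, a resonant term is a real potential.

\begin{lemma}\label{Lres}
If $C_j$ is resonant, then $C_j-i\Gamma_ju_j$ is small for a real function $\Gamma_j$ with
\begin{equation}\label{Gam}
\|\Gamma_j\|_{L^3L^\infty}\les\e\la^{1/2}S^2,\qquad\|\pa_s\Gamma_j\|_{L^2L^2}\les\e\la^{3/4}K^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
Include the input cutoffs in the symbol, and write it as $i\varphi_j(\xi_1-\xi_2+\xi_3)m(\xi_1,\xi_2,\xi_3)$. Put $\gamma(\xi)=m(\xi,\xi,\xi)$. Let $\Gamma_j$ be the form in $(u,\ol u)$ with symbol $\gamma(\frac{\xi_1+\xi_2}2)\widetilde\varphi(\xi_1)\widetilde\varphi(\xi_2)$, where $\widetilde\varphi=\sum_{|k-j|\le2}\varphi_k$. This symbol is real and symmetric, so $\Gamma_j$ is real. The bounds \eqref{Gam} follow from \eqref{S} and \eqref{M}.

The symbol of $C_j-i\Gamma_ju_j$ vanishes when $\xi_1=\xi_2=\xi_3$. It therefore equals $(\xi_1-\xi_2)m_1+(\xi_3-\xi_2)m_2$, with smooth symbols $m_1,m_2$ of size $\la^{-1/2}$. By \eqref{B2}, \eqref{B3} and \eqref{S}, the difference has $L^{3/2}L^2$ norm $O(\la^{-1/4}K^{1/2}S)$.
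\end{proof}

\section{Energy estimates I: the quartic energy inequality}\label{S4}

Let $\EE_j=K_j$ if $\la_j<\Lambda$, and $\EE_j=1$ if $\la_j\ge\Lambda$. Then $1+\la_j^{-1/200}K_j\les\EE_j\le K_j$.

\begin{proposition}\label{Pw}
For $\la>\la_*$ there are a real $\Gamma_j$ satisfying \eqref{Gam} and a function $w_j=u_j+J_j$, with frequencies in $\operatorname{sgn}(j)[e^{-2\delta}\la,e^{2\delta}\la]$, such that
\begin{gather}
(\pa_t+i\omega(D)-V_j\pa_s-i\Gamma_j)w_j=G_j,\label{eqw}\\
\|G_jw_j^h\|_{L^1L^1}+\|\LL(Y_\la,w_j)\,w_j^h\|_{L^1L^1}\les\e\jb h^2\EE_jc_j^2 .\label{G}
\end{gather}
For every $k$, with $\bar\mu=\max(\la,\la_k)$, the correction satisfies
\begin{gather}
J_j=\e\sum_{\la_l\gtrsim\la}\frac\la{\la_l}\LL(u_l),\qquad\|J_j\|_{L^3L^2}\les\e\la^{-0.8}K^{1/4}c_j,\label{J1}\\
\|J_ju_k^h\|_{L^2L^2}\les\e\jb h\bar\mu^{-3/4}K_{\bar\mu}^{1/2}c_jc_k .\label{J2}
\end{gather}
\end{proposition}

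\subsection{Analysis of the symbols}
The function $\omega(\xi)/|\xi|^{3/2}$ increases with $|\xi|$. Hence $\omega(\xi+\eta)-\omega(\xi)-\omega(\eta)\gtrsim\eta\xi^{3/2}$ for $0\le\eta\le\xi$. In the notation of \eqref{Q}, all the phases $\Phi=\omega(\xi_1+\xi_2)\mp\omega(\xi_1)\mp\omega(\xi_2)$ thus satisfy
\[
|\Phi|\gtrsim\min(\la,\nu)\mu^{3/2}.
\]
Divide the symbol of $Q_{jkl}$ by $i\Phi$ to define $B_{jkl}$, and put $B_j=\sum B_{jkl}(u_k^\pm,u_l^\pm)$. The symbols are real. They obey the usual product estimates in the coordinates $(\xi_1,\xi_2)$ if $\mu\approx\la$, and $(\xi_1,\xi_1+\xi_2)$ if $\mu\gg\la$. Consequently
\begin{equation}\label{Bk}
B_{jkl}(F,G)=\iint\mathsf b(h_1,h_2)F^{h_1}G^{h_2}\,dh_1dh_2,\qquad\|\mathsf b\|_{L^1}\les(\la/\mu)^2(\mu\nu)^{-1/2},
\end{equation}
with rapid decay outside $|h_1|\les\la^{-1}$, $|h_2|\les\min(\la,\nu)^{-1}$.

Let $\BB^\mu$ denote any sum $\sum_{\la_l\le\la_k\approx\mu}(\la_k\la_l)^{-1/2}\LL(u_k,u_l)$. Then $B_j=\sum_\mu(\la/\mu)^2\BB^\mu$, over dyadic $\mu\gtrsim\la$. With $\bar\mu=\max(\mu,\la_m)$ and amplitudes omitted in the norms, we claim that
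\begin{equation}\label{BB}
\begin{gathered}
\BB^\mu=\e\mu^{-1/2}\sum_{\la_k\approx\mu}\LL(u_k),\qquad\|\BB^\mu\|_{L^3L^2}\les\mu^{-0.8}K_\mu^{1/4},\\
\|\BB^\mu u_m^h\|_{L^2L^2}\les\jb h\bar\mu^{-3/4}K_{\bar\mu}^{1/2}.
\end{gathered}
\end{equation}
The first bound is Bernstein's inequality. For the second, comparable inputs give $\mu^{-1}S_\mu$, and separated inputs give $\mu^{-1/2}\tau_\mu^{1/2}$ by \eqref{T}. For the third, note that $K_\nu\le\nu^{1/2}K_{\bar\mu}$ for every $\nu$. If $\la_m\gg\mu$, combine the first bound with \eqref{B2}. If $\la_m\les\mu$, comparable inputs give $\mu^{-1}S_\mu^2$. For separated inputs, apply \eqref{B2} to them and Bernstein's inequality to $u_m$.

\subsection{Proof of Proposition \ref{Pw}}
Put $W_l=(\pa_t+i\omega-V_l\pa_s)u_l$. Suppressing conjugations,
\begin{equation}\label{dB}
(\pa_t+i\omega-V_j\pa_s)B_j=Q_j+\sum\big[B_{jkl}(W_k,u_l)+B_{jkl}(u_k,W_l)\big]+Z_j,
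\end{equation}
where
\[
Z_j=\sum\iint\mathsf b\,\big[(V_k^{h_1}-V_j)\pa_su_k^{h_1}u_l^{h_2}+(V_l^{h_2}-V_j)u_k^{h_1}\pa_su_l^{h_2}\big]dh_1dh_2 .
\]
We first show that the terms after $Q_j$ in \eqref{dB} are resonant or belong to $\OO_j$.

\subsubsection{The transport commutator}
By \eqref{Vdiff} and \eqref{Bk}, $Z_j=\sum_\mu(\la/\mu)\LL(Y_{C\mu},\BB^\mu)$. Since $\|\BB^\mu\|_{L^6L^\infty}\les\mu^{-1/2}S_\mu$, the part of $Y_{C\mu}$ given by \eqref{HH} produces a small term. The other part has $L^2L^2$ norm $O(\mu^{1/2}S_\mu)$. By \eqref{BB} it contributes
\[
(\la/\mu)S_\mu^2\quad\text{to \eqref{O1}},\qquad(\la/\mu)\mu^{-1/4}K_\mu^{1/2}S_\mu\quad\text{to \eqref{O2}}.
\]
Thus $Z_j\in\OO_j$. The same argument gives $\LL(Y_\la,B_j)\in\OO_j$.

In the next two steps we treat both slots of $B$ together. We write $B(u_k,W_l)$, with $\eta=\la_l$ and $\mu=\max(\eta,\la_k)$. Its kernel has size $(\la/\mu)^2(\eta\la_k)^{-1/2}$.

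\subsubsection{The quadratic part of $W_l$}
Let $u_m,u_n$ be the inputs of $Q_l$, and let $\mu'$ be their top frequency. The symbol of $Q_l$ is $O(\eta^3\mu'^{-3/2})$.

Suppose first that $\la_k\ge\la/10$. Then $\eta\les\la_k$, and after summing in $\eta$ we have a cubic term $\la^{1/2}\LL(u_k,u_m,u_n)$. By Lemma \ref{rules}(a), we may assume that $k,m,n$ are adjacent to $j$. The terms with $\eta\ge\la/10$ are resonant. If $\eta<\la/10$, the formula for $Q_l$ and \eqref{M} give $\|Q_l(u_m^\pm,u_n^\pm)\|_{L^2L^2}\les\eta^2\la^{-5/4}K^{1/2}$. These terms contribute $\la^{-1/4}K^{1/2}S$ in total, and are small.

Suppose now that $\la_k<\la/10$. The term is $\la\LL(u_k,u_m,u_n)$, and $k$ is separated from $j$ and from the larger of $m,n$. Its norm in \eqref{O1} is therefore $O(\la\tau_{\mu'}S_{\mu'})$. For \eqref{O2}, use the pairs $(m,n)$ and $(k,j)$ if $m,n$ are separated. Otherwise $m$ is separated from $j$ by (F), and we use $(m,j)$ and $(n,k)$. In both cases we obtain $\la\tau\tau_{\mu'}$, which sums to $O(\la^{-0.22}K)$.

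\subsubsection{The rest of $W_l$}
The second term on the right of \eqref{eq}, for the block $l$, produces a term of type (b) in Lemma \ref{rules}. What remains of $W_l$ has $L^{3/2}L^2$ norm $O((\eta K_\eta)^{3/4}c_l)$. By \eqref{eqlow}, this also holds for all of $W_l$ when $\eta\le\la_*$. Bernstein's inequality gives the bound $(\la/\mu)^2\mu^{-1/2}(\mu K_\mu)^{3/4}$ in \eqref{O1}.

For \eqref{O2} with $\la_k<\la/10$, the second bound in \eqref{T} gives
\[
\la^{-1/2}(\la K)^{3/4}\tau^{1/2}\le\la^{-0.05}K .
\]
If $\la_k\ge\la/10$, then $\mu\approx\la_k$, and \eqref{K} implies $\eta^{1/4}K_\eta^{3/4}\les\mu^{0.35}K_\mu^{3/4}$. Putting $u_k$ in $L^6L^\infty$ gives $(\la/\mu)^2\mu^{-0.15}K_\mu^{3/4}S_\mu$. This also sums to $O(\la^{-0.05}K)$.

Together with Proposition \ref{Peq} and Lemma \ref{Lres}, these estimates show that
\begin{equation}\label{eqv}
(\pa_t+i\omega-V_j\pa_s)(u_j-B_j)=i\Gamma_ju_j-b_\lo|D|\ol{u_{-j}}\qquad\text{modulo }\OO_j .
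\end{equation}

\subsubsection{The term $b_\lo|D|\ol{u_{-j}}$}
Let $\beta=P_{\le\la^{0.3}}b$ if $\la\ge\Lambda^{6/11}$, and $\beta=0$ otherwise. Define
\[
J_j=-B_j+\beta\,m(D)\ol{u_{-j}},\qquad m(\xi)=\frac{|\xi|}{2i\omega(\xi)} .
\]
By Lemma \ref{Lb}, uniformly in time,
\[
\|\beta\|_{L^\infty}\les\e\la^{0.15},\qquad\|\beta_s\|_{L^2}\les\e\la^{0.3},\qquad\|\beta_t-V_j\beta_s\|_{L^2}\les\e\la^{0.6}\Lambda .
\]
In particular, the second part of $J_j$ is $\e\la^{-1}\LL(u_{-j})$. The bounds \eqref{J1} and \eqref{J2} now follow from \eqref{BB}, \eqref{B2} and \eqref{S}. Also $\LL(Y_\la,w_j)\in\OO_j$, and $\Gamma_jJ_j$ is small by \eqref{Gam} and \eqref{J1}. We compute
\begin{multline*}
(\pa_t+i\omega-V_j\pa_s)(\beta m\ol{u_{-j}})=\beta|D|\ol{u_{-j}}+\beta m\ol{W_{-j}}+\beta[m,V_j\pa_s]\ol{u_{-j}}\\
+(\beta_t-V_j\beta_s)m\ol{u_{-j}}+i[\omega,\beta]m\ol{u_{-j}} .
\end{multline*}
In the second term, $Q_{-j}$ produces a term of type (b), and the rest of $W_{-j}$ produces a small term. The third term is of type (d). Hence \eqref{eqv} gives \eqref{eqw}, where $G_j$ is an element of $\OO_j$ plus terms $\LL(\alpha,u_{-j})$ with
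\[
\alpha\in\big\{\la(b_\lo-\beta),\ \ \la^{-3/2}(\beta_t-V_j\beta_s),\ \ \beta_s\big\}.
\]

If $F\in\OO_j$, then $\|Fw_j^h\|_{L^1L^1}$ obeys the bound in \eqref{G}. Indeed, \eqref{O2} handles $u_j$, while \eqref{O1} and \eqref{J1} give $\la^{-0.05}K$ for $J_j$. For the remaining terms, $j$ and $-j$ are separated, so \eqref{B2} and \eqref{J2} give
\[
\|\LL(\alpha,u_{-j})w_j^h\|_{L^1L^1}\les\jb h\|\alpha\|_{L^2L^2}\la^{-3/4}K^{1/2}c_j^2 .
\]
If $\la<\Lambda^{6/11}$, then $K=A\la^{1/2}=\EE_j$, and \eqref{b} gives $\|\alpha\|_{L^2L^2}\les\e A^{1/2}\la=\e\la^{3/4}K^{1/2}$. This suffices. If $\la\ge\Lambda^{6/11}$, then $\Lambda/\la\le\la^{7/12}K^{1/2}$, and
\[
\|\alpha\|_{L^2L^2}\les\e\big(A^{1/2}\la^{0.7}+\Lambda\la^{-0.9}+\la^{0.3}\big)\les\e\la^{0.7}K^{1/2}.
\]
The contribution is $\e\la^{-0.05}K\les\e\EE_j$. This proves \eqref{G}.\qed

\subsection{The inequality for densities}
For $\la>\la_*$ define
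\[
\mathsf v_j(\xi_1,\xi_2)=\frac{\omega(\xi_1)-\omega(\xi_2)}{\xi_1-\xi_2}.
\]
For $\la\le\la_*$ set $w_j=u_j$, $J_j=0$ and $\mathsf v_j=0$.

\begin{proposition}[Localized quartic energy inequality]\label{Pden}
Let $\rho=w_j^{h_1}\ol{w_j^{h_2}}$, and let $\mathcal J$ be the bilinear form in the same two functions with symbol $\mathsf v_j$. Then
\begin{equation}\label{den}
\|\pa_t\rho+\pa_s(\mathcal J-V_j\rho)\|_{L^1L^1}\les\e\jb{\la h_1}^5\jb{\la h_2}^5\EE_jc_j^2 .
\end{equation}
\end{proposition}
\begin{proof}
Drop the index $j$. By \eqref{eqw}, the function in \eqref{den} equals
\[
G^{h_1}\ol w^{h_2}+w^{h_1}\ol G^{h_2}-V_s\rho+(V^{h_1}-V)w_s^{h_1}\ol w^{h_2}+(V^{h_2}-V)w^{h_1}\ol w_s^{h_2}+i(\Gamma^{h_1}-\Gamma^{h_2})\rho .
\]
All terms but the last are covered by \eqref{G}. By \eqref{Gam}, the last is $O(\la|h_1-h_2|\,\la^{-1/4}K^{1/2}S)$. For $\la\le\la_*$, use \eqref{eqlow} and \eqref{HH} instead, and recall that $A^{3/4}\le\e A$.
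\end{proof}

Take $h_1=h_2=0$ and integrate. If $\la_j\ge\Lambda$, we obtain $\|w_j(t)\|_{L^2}^2\le\|w_j(0)\|_{L^2}^2+C\e c_j^2$. Since $\|J_j\|_{L^\infty L^2}\les\e c_j$, this improves \eqref{B1}. If $\la_j<\Lambda$, the improvement follows from \eqref{small}.

\section{Energy estimates II: bilinear estimates}\label{S5}

It remains to improve \eqref{B2} and \eqref{B3}. Let $\la_k\le\la_j=\la$. If $\la\le2\la_*$, Bernstein's inequality suffices, since $K\ge A$ is large. Assume $\la>2\la_*$. By \eqref{J1} and \eqref{J2},
\begin{equation}\label{transfer}
\|w_j\ol{w_k^h}-u_j\ol{u_k^h}\|_{L^2L^2}\les\e\jb h\la^{-3/4}K^{1/2}c_jc_k .
\end{equation}
This difference has frequency $O(\la)$. Thus it is enough to prove \eqref{B2} and \eqref{B3} for $w$, with an additional factor $O(\e^{1/2})$.

\subsection{The interaction functional}
Let $\rho=w_j^{h_1}\ol{w_j^{h_2}}$ and $\widetilde\rho=w_k^{h+h_3}\ol{w_k^{h+h_4}}$, with fluxes $\mathcal J$ and $\widetilde{\mathcal J}$. The functional
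\[
I(t)=\iint_{s<s'}\rho(t,s)\widetilde\rho(t,s')\,ds\,ds'
\]
is $O(c_j^2c_k^2)$. Differentiate it, use Proposition \ref{Pden}, and integrate in time. This gives
\begin{equation}\label{Mor}
\Big|\iint(\mathcal J\widetilde\rho-\rho\widetilde{\mathcal J})\,ds\,dt\Big|\les\Pi\,\e(K_j+K_k)c_j^2c_k^2+X,\qquad X:=\|(V_j-V_k^h)\rho\widetilde\rho\|_{L^1L^1}.
\end{equation}
Here $\Pi$ denotes a fixed power of $\jb{(\la_jh_1,\la_jh_2,\la_kh_3,\la_kh_4)}$. The integral on the left is a quartic form in $(w_j,\ol{w_j},w_k^h,\ol{w_k^h})$. On the hyperplane $\xi_1-\xi_2+\xi_3-\xi_4=0$ its symbol is
\[
e^{i(h_1\xi_1-h_2\xi_2+h_3\xi_3-h_4\xi_4)}\,\Theta,\qquad\Theta:=\mathsf v_j(\xi_1,\xi_2)-\mathsf v_k(\xi_3,\xi_4).
\]
Integrating in $(h_1,\dots,h_4)$, we may replace the exponential by any $C^\infty$ symbol adapted to the scales $(\la_j,\la_j,\la_k,\la_k)$. The cost is the size of that symbol.

\subsection{Separated blocks}
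Use \eqref{Vdiff} to estimate $X$. The part of $Y_\la$ given by \eqref{HH} contributes $O(\e\jb h^{1/2}\la^{-1/4}K^{1/2}\log\Lambda)$ to $V_j-V_k^h$ in $L^2L^\infty$. Also
\[
\|\rho\widetilde\rho\|_{L^2L^1}\les\|w_j\|_{L^4L^\infty}^2\|w_k\|_{L^\infty L^2}^2\les S^2c_j^2c_k^2 .
\]
The product is $O(\e\jb hKc_j^2c_k^2)$. The rest of $V_j-V_k^h$ is $O(\e\la)$ in $L^\infty L^\infty$, by the $L^1$ bound stated after \eqref{HH}. By \eqref{B2} and \eqref{transfer}, $\|\rho\widetilde\rho\|_{L^1L^1}\les\Pi\jb h^2\la^{-3/2}(K_j+K_k)c_j^2c_k^2$. Hence
\[
X\les\Pi\,\e\jb h^2(K_j+K_k)c_j^2c_k^2 .
\]
Since the blocks are separated, $|\Theta|\approx\la^{3/2}$, and $1/\Theta$ is an adapted symbol. We conclude that
\[
\|w_jw_k^h\|_{L^2L^2}^2\les\e\jb h^2\la^{-3/2}(K_j+K_k)c_j^2c_k^2 .
\]

\subsection{Adjacent blocks}
Now \eqref{Vdiff} gives $V_j-V_k^h=\la^{-1}\jb{\la h}^3\LL(Y_\la)$. Since $|\widetilde\rho|\les\la c_k^2$, the bound \eqref{G} yields
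\[
X\les\Pi\,\e\jb{\la h}^3Kc_j^2c_k^2 .
\]
On the hyperplane we have $\xi_1-\xi_4=\xi_2-\xi_3$. Therefore
\[
\Theta=\int_0^1\big[\omega'(r\xi_1+(1-r)\xi_2)-\omega'(r\xi_4+(1-r)\xi_3)\big]dr=(\xi_1-\xi_4)\Theta',
\]
where $\Theta'$ is an average of $\omega''$, so that $\Theta'\approx\la^{1/2}$. Use the adapted symbol $(\xi_1-\xi_4)/\Theta'$, which has size $\la^{1/2}$. The resulting quartic form has symbol $(\xi_1-\xi_4)(\xi_2-\xi_3)$, and hence
\[
\|\pa_s(w_j\ol{w_k^h})\|_{L^2L^2}^2\les\e\jb{\la h}^3\la^{1/2}Kc_j^2c_k^2 .
\]
This completes the proof of Proposition \ref{main}.

\appendix
\section{The Dirichlet--Neumann operator}\label{AA}

\subsection{Proof of Proposition \ref{DN}}
The conjugate velocity is holomorphic in $\Omega$, with boundary values $f/z_s$. Put $r=1/\la\le1$ and
\[
d(s,\alpha)=\int_0^\alpha\kappa(s+\alpha')\,d\alpha',\qquad
\mathsf e(s,\alpha)=\int_0^\alpha\big(e^{id(s,\alpha')}-1\big)d\alpha' .
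\]
Then $z(s+\alpha)-z(s)=(\alpha+\mathsf e)z_s(s)$ and $|d|\le\e|\alpha|^{1/2}$. For $|\alpha|\le2L$, the curve is a graph of small slope over its tangent at $z(s)$. For $|\alpha|\ge2L$, we have $|z(s+\alpha)-z(s)|\ge|\alpha|/L\ge2$. Thus $z(s)+irz_s(s)$ lies outside $\ol\Omega$, and $|r+i\alpha+i\mathsf e|\gtrsim r+|\alpha|$. Fix an integer $M\ge N+30$. Cauchy's theorem gives
\[
\int_\R f(s+\alpha)(r+i\alpha+i\mathsf e)^{-M}d\alpha=0 .
\]
On the other hand,
\[
r^{M-1}\int_\R e^{i\xi\alpha}(r+i\alpha)^{-M}d\alpha=\frac{2\pi}{(M-1)!}(r\xi)_+^{M-1}e^{-r\xi}=:\pi_M(r\xi).
\]
Since $f_j=-ib_j$ for $j>0$, we obtain the exact formula
\begin{equation}\label{Cauchy}
b_j=-i\frac{\varphi_j(D)}{\pi_M(rD)}\int_\R f(s+\alpha)\frac{r^{M-1}}{(r+i\alpha)^M}\Big[\Big(1+\frac{i\mathsf e}{r+i\alpha}\Big)^{-M}-1\Big]d\alpha .
\end{equation}

Insert an even cutoff equal to $1$ for $|\alpha|\le1$ and supported in $|\alpha|\le2$. The remaining kernel and its $\alpha$ derivative are $O(\e r^{M-1}\jb\alpha^{1-M})$, so that part goes into $r_j$. On the support of the cutoff, expand the bracket in powers of $d$. Let $R_{j,n}$ be the symmetrized term of degree $n$. For $n=1,2$ we remove the cutoff again, at the cost of another contribution to $r_j$.

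The term of degree $n$ in the bracket is a superposition, of total mass at most $C^n$, of products $\prod_id(s,t_i\alpha)$ with $0\le t_i\le1$. A block $\kappa_k$ contributes to $d$ an average of its translates, with mass $O(\min(|\alpha|,\la_k^{-1}))$ if $k\ne0$, and $O(|\alpha|)$ if $k=0$. This is $O(\jb{\alpha/r}(\la+\la_k)^{-1})$. On the support of the cutoff it is also $O(\la_k^{-1})$. We obtain \eqref{Rn} without the factor $\min(1,\la/\la_l)$. To gain that factor, integrate by parts once in $\alpha$ and use $\pa_\alpha\mathsf e=e^{id}-1$. The kernel keeps its form and acquires a factor $O(1/r)$.

The decay $\jb{\alpha/r}^{-M}$ gives smoothness of the symbols at scale $\la$. The symbol of $id$ is $(e^{i\zeta\alpha}-1)/\zeta$. Hence the symbol of each integrand in \eqref{Cauchy} is conjugated by $\alpha\mapsto-\alpha$. The integrals are real, so the symbols of $R_{j,n}$ are purely imaginary.

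The linear part of $\mathsf e$ is $i\int_0^\alpha d$. For $\kappa_k=\pa_s^2\gamma$ it equals $i[\gamma(s+\alpha)-\gamma(s)-\alpha\gamma_s(s)]$. If the last argument of $R_{j,1}$ has negative frequencies, the last two terms integrate to zero. An integration by parts in the first term gives \eqref{R1}. If the last argument is a constant $F$, an integration by parts gives $R_{j,1}(\kappa;F)=-F\pa_s^{-1}\kappa_j$. For slowly varying $F$, freeze it at the output point. The translations have length $O(r)$, so the error is as stated in \eqref{R1lo}.\qed

\subsection{Proof of Lemma \ref{Lb}}
In \eqref{tail} with $n=1$, put the top factor in $L^2$. By \eqref{small}, the other factor sums to $O(\e\mu^{1/2})$ in $L^\infty$. Thus $\sup_jc_j^{-1}\|b_j\|_{L^2}\les1+\e\sup_jc_j^{-1}\|b_j\|_{L^2}$. The supremum is finite by smoothness, and the first bound in \eqref{b} follows.

In particular, $\la_l^{-1/2}f_l$ obeys the same $L^\infty L^2$ and $L^6L^\infty$ bounds as $u_l$. Now \eqref{tail}, \eqref{S} and \eqref{growth} give \eqref{bn}. Bernstein's inequality then gives the second bound in \eqref{b}. Putting both factors in $L^6L^\infty$ gives also
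\[
\|b_j\|_{L^3L^\infty}\les\la^{-1/2}S^2c_j\les A^{1/3}\la^{-0.1}c_j .
\]

For the third bound in \eqref{b}, we may assume $\la>\la_*$. The last display and \eqref{Rn} handle $R_{j,1}(\kappa;q_0-ib)$, and \eqref{bn} handles $b_j^{\ge2}$. The terms \eqref{R1} remain, with $l<0<k$ and $\mu=\la_k\gtrsim\max(\la,\la_l)$. If $\la_l\ll\mu$, then \eqref{B2} gives $\la\mu^{-2}\la_l^{1/2}A^{1/2}\mu^{-1/2}$. If $\la_l\approx\mu$, then \eqref{M} gives $A^{1/2}\mu^{-1}$. Both sum to $O(A^{1/2}\la^{-1})$.

By \eqref{B1} and \eqref{b}, $\|q\|_{L^2}+\|U\|_{L^2}+\|\kappa\|_{L^\infty}\les\e\Lambda^{1/2}$. This proves the bound for $T$. Since $L^1\subset B^{-1}_{2,1}$ and $\sum_j\la_jc_j\les\e\Lambda$, it also gives
\[
\|\psi_t\|_{B^{-1}_{2,1}}+\|Tq+U^2\|_{B^{-1}_{2,1}}+\|(T-q)U\|_{B^{-1}_{2,1}}\les\e\Lambda .
\]
Differentiating the trace of the complex potential in time gives the shape derivative formula
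\[
U_t=\NN(\psi_t-Tq-U^2)+\pa_s\big((T-q)U\big).
\]
As $\NN$ is symmetric, \eqref{bt} will follow from
\begin{equation}\label{Ndual}
\|\NN\chi\|_{B^1_{2,\infty}}\les\|\chi\|_{H^2}.
\end{equation}
Apply Proposition \ref{DN} to $f=\chi_s-i\NN\chi$. In \eqref{Rn}, put the top factor in $L^2$ and the others in $L^\infty$. Since $\sum_l\|f_l\|_{L^\infty}\les\|f\|_{B^1_{2,\infty}}$, we get $\la\|b_j\|_{L^2}\les\e\|f\|_{B^1_{2,\infty}}$ for $j\ne0$. Lemma \ref{Len} bounds the lowest block, and \eqref{Ndual} follows by absorption.\qed

\section{Local existence}\label{AB}

The local theory at high regularity is not new; see \cite{AS,WY1}. We include the argument in the form used here.

\begin{proposition}\label{local}
Every smooth state generates a unique smooth solution on a time interval whose length is bounded below in terms of $g$, $\sigma$, $\CC(0)$, and the $H^{12}$ norms of the data.
\end{proposition}
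\begin{proof}
Work with $(\theta,\psi,y)\in\mathcal X^m=H^{m+1}\times H^{m+1/2}\times L^2$, $m\ge8$, with $\theta$ close in $L^\infty$ to its initial value. In the last equation of \eqref{HE}, replace $y$ by $P_0y+(1-P_0)\pa_s^{-1}\sin\theta$. This is harmless, because the first two equations imply $\pa_t(y_s-\sin\theta)=0$. Call a map \emph{regular} if it is Lipschitz on bounded sets and its norm is at most linear in the $\mathcal X^m$ norm, with a constant depending on the $\mathcal X^8$ norm.

For two nearby curves $z,\widetilde z$, the map $Z(s+ir)+\widetilde z(s)-z(s)$ is a bi-Lipschitz extension of $\widetilde z$, where $Z$ is as in Lemma \ref{Len}. The pulled-back Dirichlet forms differ by $O(\|\widetilde\theta-\theta\|_{L^\infty})$. Hence $U$ is regular with values in $H^{-1/2}$.

After a rescaling, Proposition \ref{DN} applies with $N>m$. By \eqref{Rn}, the map $f\mapsto b$ gains one derivative, up to the regularity of $\theta$. The remainder $r_j$ depends in a Lipschitz way on $\theta\in L^\infty$. Iterating, $U\in H^{m-1/2}$ and $b\in H^{m+1}$ are regular. If $f$ is the only high frequency input in \eqref{exp}, its frequency is positive, so it equals $-ib$ there. Together with \eqref{R1lo}, this gives
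\[
b_{ss}=-\mathsf T_q\kappa_s-\mathsf T_U|D|\kappa
\]
modulo a regular map into $H^m$. Here $\mathsf T$ denotes the paraproduct. At frequencies $\gtrsim1$, the function $u=a(D)\kappa-i|D|^{1/2}\psi$ therefore solves
\begin{gather*}
(\pa_t+i\omega)u=\mathsf T_{T-q}\pa_su+\tfrac{5i}4\mathsf T_{\kappa^2}|D|^{1/2}u+\mathcal A\ol u+\mathcal R,\\
\mathcal A=-\mathsf T_U|D|+\tfrac i4\mathsf T_{\kappa^2}|D|^{1/2},
\end{gather*}
where $\mathcal R$ is regular into $H^m$. The low frequencies of $\theta,\psi$, and the function $y$, solve equations with regular right-hand sides in $L^2$.

The first two operators on the right are skew-adjoint modulo bounded operators. The substitution $u\mapsto u-\mathcal A(2i\omega)^{-1}\ol u$, made at sufficiently high frequencies, removes $\mathcal A\ol u$ modulo bounded operators. It requires $U_t,\kappa_t\in L^\infty$, which the equations provide. With prescribed coefficients, the linear equation and its adjoint thus satisfy energy estimates without loss in every Sobolev space, and the linear equation is well posed.

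Now iterate, evaluating the coefficients and $\mathcal R$ at the previous iterate. On a short interval the iterates are bounded in $\mathcal X^{11}$ and contract in $\mathcal X^{10}$. The same difference estimate gives uniqueness. Since the $\mathcal X^m$ estimates are linear in the top norm, smoothness persists on this interval.
\end{proof}

\end{document}
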